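\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LT}[2]{L^{\mathrm{cl}}_{#1,#2}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{An isoperimetric form of the Berezin inequality on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Riesz means of the Dirichlet eigenvalues of a convex domain in $\R^n$, $n\geq2$. For every order $\sigma>2$ and all large values of the cut-off $\Lambda$, we prove that the ball is the unique maximizer among convex domains of given volume. This determines exactly the best remainder in the Berezin inequality that can be expressed through the volume. Until now the maximizers were only known to approach a ball as $\Lambda\to\infty$. The threshold is sharp, as the statement fails for each $0<\sigma<2$.

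When the order is large enough we show that the ball is optimal for every $\Lambda$. For convex domains this strengthens both the Faber--Krahn inequality and Luttinger's inequality for the heat trace.
\end{abstract}

\maketitle

\section{Introduction}

Consider a bounded open set $\Omega\subset\R^n$, $n\geq 2$, and list the eigenvalues of its Dirichlet Laplacian $-\Delta_\Omega$, with multiplicity, as $0<\lambda_1(\Omega)\leq\lambda_2(\Omega)\leq\dots$. Our subject is the Riesz means
\[
\Tr(-\Delta_\Omega-\Lambda)_-^\sigma=\sum_{k}(\Lambda-\lambda_k(\Omega))_+^\sigma .
\]
For $\sigma\geq1$ they obey the inequality of Berezin \cite{Berezin},
\begin{equation}\label{eq:Berezin}
\Tr(-\Delta_\Omega-\Lambda)_-^\sigma\leq \LT{\sigma}{n}|\Omega|\Lambda^{\sigma+n/2},
\qquad \LT{\sigma}{n}=\frac{\Gamma(\sigma+1)}{(4\pi)^{n/2}\Gamma(\sigma+1+n/2)} .
\end{equation}
The case $\sigma=0$ is P\'olya's conjecture, which was recently proved for balls \cite{FLPS} and for simply connected planar domains \cite{TangWang}.

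Much work has gone into subtracting a remainder from the right-hand side of \eqref{eq:Berezin}, see \cite{Melas,Weidl,GW,GLW} and, for convex domains, the paper of Larson \cite{Larson17}. These bounds are not attained. To find the best bound in terms of the volume one has to find the domain which maximizes the Riesz mean. For small $\Lambda$ this is the ball, by the Faber--Krahn inequality. For large $\Lambda$ the ball is favoured by the perimeter term in Weyl's law. It has many multiple eigenvalues, however, and splitting them tends to increase the Riesz mean. Our main result decides between these two effects.

We write $\Omega^*$ for a ball with $|\Omega^*|=|\Omega|$, and $\mathcal A(\Omega)=\min_x|\Omega\triangle(x+\Omega^*)|/|\Omega|$ for the Fraenkel asymmetry.

\begin{theorem}\label{thm:large}
Let $n\geq2$ and $\sigma>2$. There are $c,\Lambda_0>0$, depending only on $n$ and $\sigma$, such that for every bounded, convex domain $\Omega\subset\R^n$ and every $\Lambda\geq\Lambda_0|\Omega|^{-2/n}$,
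\[
\Tr(-\Delta_\Omega-\Lambda)_-^\sigma\leq\Tr(-\Delta_{\Omega^*}-\Lambda)_-^\sigma-c\,\mathcal A(\Omega)^2\,|\partial\Omega^*|\,\Lambda^{\sigma+(n-1)/2}.
\]
\end{theorem}

The number $2$ cannot be lowered. Here and below $B$ is the unit ball and $\Sp=\partial B$.

\begin{proposition}\label{prop:sharp}
Let $0<\sigma<2$ and let $\Lambda$ be any of the infinitely many eigenvalues of $B$ with a non-radial eigenfunction. Then there are smooth convex domains $\Omega$ arbitrarily close to $B$, with $|\Omega|=|B|$, such that $\Tr(-\Delta_\Omega-\Lambda)_-^\sigma>\Tr(-\Delta_B-\Lambda)_-^\sigma$.
\end{proposition}

For large $\sigma$ no condition on $\Lambda$ is needed.

\begin{theorem}\label{thm:all}
For each $n\geq2$ there is a number $\sigma_0$ such that for all $\sigma\geq\sigma_0$, all $\Lambda>0$ and every bounded, convex domain $\Omega\subset\R^n$,
\[
\Tr(-\Delta_\Omega-\Lambda)_-^\sigma\leq\Tr(-\Delta_{\Omega^*}-\Lambda)_-^\sigma .
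\]
If $\Lambda>\lambda_1(\Omega^*)$, equality holds only when $\Omega$ is a ball.
\end{theorem}

Luttinger \cite{Luttinger} showed that the ball maximizes $\sum_ke^{-t\lambda_k}$, and hence $\sum_k\phi(\lambda_k)$ for every completely monotone $\phi$. For convex domains it now follows that finitely many derivatives of $\phi$ suffice.

\begin{corollary}
Let $m\geq\sigma_0+1$ be an integer. Assume that $\phi\in C^m(0,\infty)$ satisfies $(-1)^m\phi^{(m)}\geq0$, and that $\phi,\dots,\phi^{(m-1)}$ vanish at infinity. Then $\sum_k\phi(\lambda_k(\Omega))\leq\sum_k\phi(\lambda_k(\Omega^*))$ for every bounded, convex domain $\Omega\subset\R^n$.
\end{corollary}

\begin{proof}
We have $(m-1)!\,\phi(\lambda)=\int_0^\infty(\Lambda-\lambda)_+^{m-1}(-1)^m\phi^{(m)}(\Lambda)\,d\Lambda$. Now sum over the eigenvalues and use Theorem~\ref{thm:all}.
\end{proof}

The maximization of Riesz means over convex domains was introduced by Larson \cite{Larson19} and developed by Frank and Larson \cite{FL20,FL26}; see \cite{FLsurvey} for a survey. These works, which are the closest to ours, show that the maximizers converge to a ball as $\Lambda\to\infty$, for $\sigma\geq1$ and for some smaller exponents. They rest on two-term asymptotics, whose error does not vanish at the ball. They therefore cannot compare the ball with nearby domains. For a fixed number of eigenvalues the neighbourhood of the ball is studied in \cite{BDV,BLNP,Baur}. What we need is an estimate in which the number of eigenvalues is unbounded.

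To get close to the ball we use the following two results, in which $r$ is the inradius of $\Omega$.

\begin{theorem}[\cite{Larson17}, Theorem~1.1]\label{thm:Larson}
For $\sigma\geq3/2$ there is a constant $C(\sigma,n)>0$ such that, for bounded, convex $\Omega\subset\R^n$ and $\Lambda>\pi^2/(4r^2)$,
\[
\Tr(-\Delta_\Omega-\Lambda)_-^\sigma\leq\LT{\sigma}{n}|\Omega|\Lambda^{\sigma+n/2}-C(\sigma,n)\LT{\sigma}{n-1}|\partial\Omega|\Lambda^{\sigma+(n-1)/2}.
\]
For $\Lambda\leq\pi^2/(4r^2)$ the left-hand side is zero.
\end{theorem}

\begin{theorem}[\cite{FL20}, Theorem~1.2]\label{thm:FL}
For $\sigma\geq1$, $\Lambda>0$ and bounded, convex $\Omega\subset\R^n$,
\[
\Tr(-\Delta_\Omega-\Lambda)_-^\sigma=\LT{\sigma}{n}|\Omega|\Lambda^{\sigma+n/2}-\Bigl(\tfrac14\LT{\sigma}{n-1}+O\bigl((r\sqrt\Lambda)^{-1/11}\bigr)\Bigr)|\partial\Omega|\Lambda^{\sigma+(n-1)/2},
\]
with an implied constant depending only on $n$ and $\sigma$.
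\end{theorem}

The second theorem is stated in \cite{FL20} for $\sigma=1$. Larger $\sigma$ follow by the Aizenman--Lieb integration in $\Lambda$ \cite{AL}.

Near the ball we follow the strategy of Fuglede \cite{Fuglede}, and show that the second variation is negative along a path from $B$ to $\Omega$. The boundary may move by many wavelengths along this path, so individual eigenvalues cannot be expanded around those of $B$. Instead, in Section~\ref{sec:variation}, we express the second variation at any convex domain through a single kernel on the boundary. The formula has the same shape as the one for non-local perimeters in \cite{F2M3}, except that our kernel need not be positive. The condition $\sigma>2$ is what gives this kernel a uniformly bounded second moment. Theorem~\ref{thm:large} and Proposition~\ref{prop:sharp} are proved in Section~\ref{sec:large}, and Theorem~\ref{thm:all} in Section~\ref{sec:all}.

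The constants $\Lambda_0$ and $\sigma_0$ come from compactness and are not explicit. We leave open the case $\sigma=2$, and the question of whether convexity can be dropped.

\section{The second variation of the Riesz means}\label{sec:variation}

Fix $\sigma>2$. Let $f(\lambda)=(1-\lambda)_+^\sigma$, extended to the closed unit disc as $(1-z)^\sigma$, and put $F(\Omega)=\sum_kf(\lambda_k(\Omega))$. By scaling,
\[
\Tr(-\Delta_\Omega-R^2)_-^\sigma=R^{2\sigma}F(R\Omega).
\]

Let $\Omega$ be smooth, bounded and convex, with outer normal $\nu$. Write $H=-\Delta_\Omega$, let $u_k$ be real orthonormal eigenfunctions, and set $\psi_k=-\partial_\nu u_k$. With $p_t$ the heat kernel and $x,y\in\partial\Omega$, define
\[
g_{t,x}=-\partial_{\nu_x}p_t(x,\cdot),\qquad
q_t(x,y)=\langle g_{t/2,x},g_{t/2,y}\rangle=\sum_ke^{-t\lambda_k}\psi_k(x)\psi_k(y).
\]
Comparison with the supporting half-space at $x$ gives
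\begin{equation}\label{eq:gauss}
0\leq g_{t,x}(y)\leq Ct^{-(n+1)/2}e^{-c|x-y|^2/t},\qquad 0\leq q_t(x,y)\leq Ct^{-1-n/2}e^{-c|x-y|^2/t}.
\end{equation}
For $x\neq y$ let $A_z(x,y)=\partial_{\nu_x}\partial_{\nu_y}(H-z)^{-1}(x,y)$. Then
\begin{equation}\label{eq:A}
A_z=\int_0^1e^{tz}q_t\,dt+S_z,\qquad S_z(x,y)=e^z\langle g_{1/2,x},(H-z)^{-1}g_{1/2,y}\rangle .
\end{equation}
On the unit circle $|S_z|\leq C/|z-1|$. Since $\sigma>2$ we can therefore define the real symmetric kernel
\begin{equation}\label{eq:K}
K(x,y)=\frac1{2\pi i}\oint_{|z|=1}f'(z)A_z(x,y)^2\,dz .
\end{equation}
The first term in \eqref{eq:A} is entire in $z$, so Cauchy's formula yields
\begin{equation}\label{eq:split}
K=2\int_0^1q_t\,b_t\,dt+\frac1{2\pi i}\oint_{|z|=1}f'(z)S_z^2\,dz,
\end{equation}
where
\[
b_t(x,y)=-\langle g_{1/2,x},f'(H)e^{(1+t)H}g_{1/2,y}\rangle=-\sum_kf'(\lambda_k)e^{t\lambda_k}\psi_k(x)\psi_k(y).
\]
Both $b_t$ and the last term in \eqref{eq:split} are bounded by a constant depending only on $n$ and $\sigma$. These definitions also make sense in a half-space, whose kernel we denote by $K_\infty(|x-y|)$.

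\begin{lemma}\label{lem:variation}
Let $v\in C^\infty(\Sp)$ have mean zero, and suppose that the domains
\[
\Omega_s=\{\rho\theta:\ \theta\in\Sp,\ 0\leq\rho<R(1+sv(\theta))^{1/n}\},\qquad 0\leq s\leq1,
\]
are convex. Then $s\mapsto F(\Omega_s)$ is $C^2$, its derivative vanishes at $s=0$, and
\[
-\frac{d^2}{ds^2}F(\Omega_s)=\iint\Bigl(\frac{(w(x)-w(y))^2}{2}-w(x)^2\,\frac{(y-x)\cdot\nu_y}{y\cdot\nu_y}\Bigr)K(x,y)\,d\omega(x)\,d\omega(y).
\]
Here $K$ is the kernel of $\Omega_s$, $d\omega=(x\cdot\nu)\,dS$ on $\partial\Omega_s$, and $w=v/(n(1+sv))$ is evaluated at $x/|x|$.
\end{lemma}

\begin{proof}
The eigenvalues can be arranged in branches that are analytic in $s$, and $f\in C^2$. Hence $F(\Omega_s)$ is $C^2$. Fix $s$. As $f'(1)=f''(1)=0$, only the branches below $1$ contribute to the first two derivatives. The contour in \eqref{eq:K} may also be shrunk slightly, so that it avoids the spectrum.

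The boundary moves with velocity $X=wx$. Put $\Theta=-\sum_kf'(\lambda_k)|\nabla u_k|^2$. Hadamard's formula (see \cite{HP}) gives
\begin{equation}\label{eq:first}
\frac d{ds}F(\Omega_s)=\int\Theta w\,d\omega=\frac{R^n}n\int_\Sp\Theta(x_s(\theta))\,v(\theta)\,d\theta,
\end{equation}
where $x_s(\theta)$ is the boundary point in the direction $\theta$. This is zero at $s=0$, since $\Theta$ is then constant on the boundary.

Let $\mathcal P_z$ be the Poisson operator of $-\Delta-z$. Near an eigenvalue $\lambda$,
\[
\mathcal P_z=\frac1{\lambda-z}\sum_{\lambda_k=\lambda}u_k\otimes\psi_k+\mathcal P^\lambda+O(z-\lambda).
\]
Set $A^\lambda=-\partial_\nu\mathcal P^\lambda$. When the boundary has normal velocity $\phi$, Hadamard's formula for the Green function says that the kernel of $(H-z)^{-1}$ has derivative $\mathcal P_z\phi\mathcal P_z^{\mathsf T}$. We multiply by $f'(z)$, take residues, and use that $\nabla u_k=-\psi_k\nu$ on the boundary. It follows that the derivative of $\Theta$ at a boundary point moving with velocity $X$ is $\mathcal T(X\cdot\nu)+X\cdot\nabla\Theta$, where
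\begin{equation}\label{eq:T}
\mathcal T\phi=\sum_{\lambda_k=\lambda_l}f''(\lambda_k)\psi_k\psi_l\int\psi_k\psi_l\phi\,dS-2\sum_kf'(\lambda_k)\psi_kA^{\lambda_k}(\psi_k\phi).
\end{equation}
Thus $\mathcal T$ is a symmetric pseudodifferential operator of order one. By the residue theorem its kernel off the diagonal is $K$. In particular $\mathcal T\phi(x)=\int K(x,y)\phi(y)\,dS(y)$ whenever $\phi$ vanishes to second order at $x$.

Translation invariance gives $\partial_i\Theta=-\mathcal T\nu_i$. Differentiating \eqref{eq:first}, we therefore get
\[
\frac{d^2}{ds^2}F(\Omega_s)=\int\mathcal T_y\bigl[w(x)w(y)\,y\cdot\nu_y-w(x)^2\,x\cdot\nu_y\bigr](x)\,d\omega(x).
\]
Write $2w(x)w(y)=w(x)^2+w(y)^2-(w(x)-w(y))^2$. By the symmetry of $\mathcal T$ the term $w(y)^2$ may be replaced by $w(x)^2$. Both $(w(x)-w(y))^2$ and $(y-x)\cdot\nu_y$ vanish to second order at $y=x$, and the formula follows.
\end{proof}

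The next estimate is uniform in the size of the domain and does not involve its curvature.

\begin{lemma}\label{lem:decay}
Let $\Omega$ be smooth and convex with $\frac R2B\subset\Omega\subset2RB$, $R\geq1$, and put $\alpha=(\sigma-2)/2$. Then, for $x,y\in\partial\Omega$ and $T\geq1$,
\[
|K(x,y)|\leq C(1+|x-y|^{-n}),\qquad\int_{|x-y|\geq T}|K(x,y)|\,dS(y)\leq CT^{-2-\alpha},
\]
where $C$ depends only on $n$ and $\sigma$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:gauss} and \eqref{eq:split}. The first term of \eqref{eq:split} has Gaussian decay, so it remains to estimate $S_z$. We use multipliers of Rellich type, as in \cite{HT}. For a real function $U$ in the domain of $H$ and a smooth vector field $X$,
\begin{align*}
\int_{\partial\Omega}X\cdot\nu\,(\partial_\nu U)^2\,dS&=\int_\Omega\Bigl(2\nabla U\cdot DX\,\nabla U-\tfrac12U^2\Delta\Div X\Bigr)dy\\
&\quad-\int_\Omega(2X\cdot\nabla U+U\Div X)\,(H-1)U\,dy .
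\end{align*}
Take $X=y$. By convexity $y\cdot\nu\geq R/2$, and so
\begin{equation}\label{eq:Rellich}
\|\partial_\nu U\|^2_{L^2(\partial\Omega)}\leq C\mathcal Q(U),\qquad\mathcal Q(U)=\|U\|_{H^1}\bigl(R^{-1}\|U\|_{H^1}+\|(H-1)U\|\bigr).
\end{equation}
This extends to complex $U$.

Now fix $x\in\partial\Omega$ and choose coordinates with $x=0$ and $\Omega\subset\{y_1>0\}$. For $X=-e^{-y_1}e_1$ the first integral over $\Omega$ equals $2\|\partial_1(e^{-y_1/2}U)\|^2$. By \eqref{eq:Rellich} this is at most $C\mathcal Q(U)$. Integrating in $y_1$ we obtain $\|e^{-y_1}U\|^2\leq C\mathcal Q(U)$.

Let $g=g_{1,x}$. For $\eta\leq4$ let $\Pi_\eta$ be the spectral projection of $H$ for $[1-\eta,1+\eta]$. By the last bound and \eqref{eq:gauss},
\[
\|\Pi_\eta g\|^2\leq\|e^{y_1}g\|\,\|e^{-y_1}\Pi_\eta g\|\leq C(\eta+R^{-1})^{1/2}\|\Pi_\eta g\|,
\]
so that
\begin{equation}\label{eq:window}
\|\Pi_\eta g\|^2\leq C(\eta+R^{-1}).
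\end{equation}

Let $|z|=1$, $\eta=|z-1|>0$ and $U=(H-z)^{-1}g$. Then $S_z(x,\cdot)=-e^z\partial_\nu U$. For $\lambda\geq0$ we have $|\lambda-z|\geq c(\eta+|\lambda-1|)$. Split $U$ spectrally at $|\lambda-1|=\eta,2\eta,4\eta,\dots$, stopping at the first value that is at least $2$. The unbounded piece $U_\infty$ satisfies $\|(H+1)U_\infty\|\leq C$. Applying \eqref{eq:window} to the other pieces and \eqref{eq:Rellich} to all of them, we find
\[
\|U\|_{H^1}\leq C\frac{(\eta+R^{-1})^{1/2}}\eta,\qquad\|\partial_\nu U\|_{L^2(\partial\Omega)}\leq C\Bigl(\log\frac4\eta+\frac1{\eta R}\Bigr).
\]

Decay in $y$ comes from the Combes--Thomas argument. Let $\rho=\exp(\eps\eta\sqrt{1+|y|^2})$ with $0<\eps\leq1$. Then $\rho U=U+U'$, where
\[
U'=(H-z)^{-1}\zeta,\qquad\zeta=(\rho-1)g-2\nabla\rho\cdot\nabla U-U\Delta\rho .
\]
We have $\|\zeta\|\leq C\eta+C\eps\eta\|\rho U\|_{H^1}$ and $\eta\|U'\|_{H^1}+\|(H-1)U'\|\leq C\|\zeta\|$. For a small fixed $\eps$ this gives $\|\zeta\|^2\leq C(\eta+R^{-1})$, and hence $\mathcal Q(U')\leq C(1+(\eta R)^{-1})^2$. By \eqref{eq:Rellich}, the bound for $\partial_\nu U$ therefore holds also for $\rho\,\partial_\nu U$. Consequently
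\[
\int_{|x-y|\geq T}\oint|f'||S_z|^2\,|dz|\,dS(y)\leq C\int_0^2\eta^{\sigma-1}e^{-c\eta T}\Bigl(\log^2\frac4\eta+\frac1{\eta^2R^2}\Bigr)d\eta .
\]
The right-hand side is at most $C(T^{-\sigma}\log^2(2T)+R^{-2}T^{2-\sigma})$. Only $T\leq4R$ is of interest, so this proves the lemma.
\end{proof}

Recall that a bounded convex domain containing the origin can be written as $\{h<1\}$, where its \emph{gauge} $h$ is convex and positively homogeneous of degree one. By radial projection we regard its kernel as a function on $\Sp\times\Sp$. The kernel of the ball $RB$ is denoted by $K_R$.

\begin{lemma}\label{lem:limit}
Let $K_j$ be the kernel of the smooth convex domain $R_j\{h_j<1\}$. Assume that $h_j\to1$ in $C^{1,\gamma}(\Sp)$ for some $\gamma>0$, and that $R_j\to R\in(\sqrt{\lambda_1(B)},\infty]$. Then, for large $j$, the kernels $K_j$ are bounded from below by a common constant. If $R<\infty$, then $K_j\to K_R$ uniformly away from the diagonal. If $R=\infty$ and $0<r<T$, then
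\[
K_j(\theta,\theta')-K_\infty(R_j|\theta-\theta'|)\to0\quad\text{uniformly for }r\leq R_j|\theta-\theta'|\leq T .
\]
\end{lemma}

\begin{proof}
Choose any boundary point of each domain, and move it rigidly to the origin with a fixed normal. The domains then converge locally to a ball of radius $R$ or to a half-space. Their heat kernels converge pointwise, and their resolvents converge strongly.

For fixed $t$ and $y$ the functions $p_t(\cdot,y)$ and their Laplacians are uniformly bounded. The boundaries are uniformly $C^{1,\gamma}$, so by \cite[Section~8.11]{GT} the gradients are equicontinuous up to the boundary. Together with \eqref{eq:gauss} this shows that $g_{t,x_j}$ converges in $L^2$ whenever the boundary points $x_j$ converge. Hence $q_t$, $b_t$ and $S_z$ converge locally uniformly, in the case of $b_t$ also uniformly in $t\in[0,1]$. Dominated convergence in \eqref{eq:split} gives the convergence of $K_j$. It is uniform because the base points were arbitrary.

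The limit operator has spectrum below $1$, so in the limit domain $b_t(x,x)\geq b_0(x,x)>0$. There is thus an $r_0>0$ such that $b_t(x,y)\geq0$ for $|x-y|\leq r_0$, $t\in[0,1]$ and large $j$. As $q_t\geq0$, the lower bound follows from \eqref{eq:split} and Lemma~\ref{lem:decay}.
\end{proof}

Applying the last two lemmas to large balls, we see that $K_\infty$ is bounded from below and obeys the bounds of Lemma~\ref{lem:decay}. We now show that the quadratic form it defines is positive. For $\rho\geq0$ put
\[
\beta=\frac12\int_{\R^{n-1}}|x|^2K_\infty(|x|)\,dx,\qquad m_{r,T}(\rho)=\int_{r<|x|<T}(1-\cos\rho x_1)K_\infty(|x|)\,dx .
\]

\begin{lemma}\label{lem:half}
We have $\beta>0$. Moreover, there is a $c_0>0$ such that $m_{r,T}(\rho)\geq c_0\min(\rho^2,1)$ for all $\rho\geq0$, all small $r$ and all large $T$.
\end{lemma}

\begin{proof}
Let $m=m_{0,\infty}$. We claim that
\begin{equation}\label{eq:m}
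m(\rho)=\frac1\pi\int_{\R^{n-1}}\int_0^1|f'(\lambda)|\,\Bigl[(\lambda-|\xi|^2)(|\xi+\rho e_1|^2-\lambda)\Bigr]_+^{1/2}\frac{d\lambda\,d\xi}{(2\pi)^{n-1}} .
\end{equation}
Let $A_z^\eps$ be obtained by omitting $t<\eps$ in \eqref{eq:A}. By \eqref{eq:gauss} and \eqref{eq:split}, using $A_z^\eps$ in \eqref{eq:K} changes $m(\rho)$ by $O(\rho^2\sqrt\eps)$. The Fourier transform of $q_t$ is $(4\pi)^{-1/2}t^{-3/2}e^{-t|\xi|^2}$. Hence, first for $\operatorname{Re}z<0$ and then by analyticity,
\[
\widehat{A_z^\eps}(\xi)=-\sqrt{|\xi|^2-z}+\frac1{\sqrt{\pi\eps}}+\int_0^\eps\frac{1-e^{t(z-|\xi|^2)}}{2\sqrt\pi\,t^{3/2}}\,dt .
\]
The last term is entire in $z$, real for real $z$, and locally uniformly $O(\sqrt\eps)$. By Plancherel's theorem,
\[
\int(1-\cos\rho x_1)(A_z^\eps)^2\,dx=\frac12\int\bigl(\widehat{A_z^\eps}(\xi+\rho e_1)-\widehat{A_z^\eps}(\xi)\bigr)^2\frac{d\xi}{(2\pi)^{n-1}} .
\]
For fixed $\xi$ call the last integrand $\Phi(z)$. Collapsing the contour onto the real axis gives
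\[
\frac1{2\pi i}\oint f'\Phi\,dz=\frac1\pi\int_0^1|f'(\lambda)|\operatorname{Im}\Phi(\lambda+i0)\,d\lambda .
\]
Only a bounded set of $\xi$ contributes, and letting $\eps\to0$ we arrive at \eqref{eq:m}.

Since $\int_a^{a'}\sqrt{(\lambda-a)(a'-\lambda)}\,d\lambda=\frac\pi8(a'-a)^2$, formula \eqref{eq:m} shows that $m(\rho)\geq c\min(\rho^2,\rho)$. In particular $\beta=(n-1)\lim_{\rho\to0}m(\rho)/\rho^2>0$.

As $m$ is unbounded and $K_\infty$ is bounded from below, $\int_{r<|x|<1}K_\infty\,dx\to\infty$ when $r\to0$. For $r\leq r_1\leq1\leq T$ we have $m_{r,T}\geq m_{r_1,1}-C$. By the Riemann--Lebesgue lemma we can fix $r_1$ and $\rho_1$ so that this is at least $1$ for $\rho\geq\rho_1$. For $\rho\leq\rho_1$ we use $|m_{r,T}(\rho)-m(\rho)|\leq C(r+T^{-\alpha})\rho^2$.
\end{proof}

\section{Optimality of the ball for large $\Lambda$}\label{sec:large}

We call a bounded convex domain \emph{normalized} if it has volume $|B|$ and barycentre $0$. For such a domain, with gauge $h$, let
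\[
\delta(\Omega)=\min\bigl(1,\|h-1\|_{L^2(\Sp)}\bigr).
\]
Suppose that $\delta=\delta(\Omega)$ is small. The convex function $h$ is then uniformly Lipschitz, so $\|h-1\|_{L^\infty(\Sp)}\leq C\delta^{2/(n+1)}$. On $\Sp$ we have $h^2+|\nabla_\Sp h|^2=|\nabla h|^2\leq\max_\Sp h^2$. Therefore
\begin{equation}\label{eq:Lip}
\|h-1\|_{W^{1,\infty}(\Sp)}\leq C\delta^{1/(n+1)} .
\end{equation}
In particular $\mathcal A(\Omega)\leq C\delta(\Omega)$. For small $\delta$, Fuglede's theorem on nearly spherical domains \cite{Fuglede} gives
\begin{equation}\label{eq:Fuglede}
|\partial\Omega|-|\partial B|\geq c\,\delta(\Omega)^2 .
\end{equation}

We write $\varphi_\ell$ for the component of $\varphi\in L^2(\Sp)$ in the spherical harmonics of degree $\ell$, and set $\kappa_\ell=\ell(\ell+n-2)$. Let $P_\ell=P_\ell(\theta\cdot\theta')$ be the zonal harmonic with $P_\ell(1)=1$, and put $P_\infty=0$. For an integrable zonal kernel $k$ the Funk--Hecke formula reads
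\begin{equation}\label{eq:FH}
\frac12\iint(\varphi(\theta)-\varphi(\theta'))^2k\,d\theta\,d\theta'=\sum_\ell\|\varphi_\ell\|^2\int_\Sp(1-P_\ell)\,k\,d\theta' .
\end{equation}

\begin{proposition}\label{prop:local}
Let $\Omega_j$ be normalized convex domains with gauges $h_j$ and with $0<\delta_j=\delta(\Omega_j)\to0$. Let $R_j\to R\in(\sqrt{\lambda_1(B)},\infty]$, assume that $R_j\delta_j^{22}$ is bounded, and put
\[
d_j=\frac{F(R_jB)-F(R_j\Omega_j)}{R_j^{n-1}\delta_j^2}.
\]
\begin{enumerate}
\item[(a)] If $R=\infty$, then $\liminf d_j>0$.
\item[(b)] Let $R<\infty$. Assume that $a_\ell=\lim\delta_j^{-2}\|(h_j-1)_\ell\|^2$ exists for every $\ell$, and set $a_\infty=1-\sum_\ell a_\ell$. Then $a_0=a_1=0$ and
\[
\liminf d_j\geq\frac{R^{n+1}}2\sum_{2\leq\ell\leq\infty}a_\ell\int_\Sp(P_1-P_\ell)K_R\,d\theta'>-\infty .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We mostly omit the index $j$.

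\emph{Step 1: reduction to the second variation.}
Average the gauge over rotations, using a smooth probability density on $SO(n)$ concentrated at scale $\delta^{25}$ around the identity. Multiply by a constant to restore the volume. The result is a smooth gauge $\tilde h$ which obeys \eqref{eq:Lip}, with $|\tilde h-h_j|\leq C\delta^{25}$ on $\Sp$ and $\|\tilde h\|_{C^2(\Sp)}\leq C\delta^{-25}$. By interpolation, $\tilde h\to1$ in $C^{1,\gamma}(\Sp)$ for $\gamma=1/(30(n+1))$.

The new domain lies between the dilates $(1\pm C\delta^{25})\Omega_j$. By domain monotonicity and \eqref{eq:Berezin}, the replacement changes $F$ by at most $C\delta^{25}R_j^n\leq C\delta^3R_j^{n-1}$.

Let $v=\tilde h^{-n}-1$, which has mean zero, and consider the domains $\Omega_s$ of Lemma~\ref{lem:variation} with radius $R_j$. Such a domain is convex if and only if, along each great circle,
\[
G_s=n(1+sv)-sv''+\frac{n+1}n\,\frac{s^2v'^2}{1+sv}\geq0 .
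\]
This holds for large $j$, because $G_1\geq0$ and
\[
G_s=sG_1+(1-s)\Bigl(n-\frac{n+1}n\,\frac{sv'^2}{(1+v)(1+sv)}\Bigr).
\]

By Taylor's formula, $F(\Omega_{s=1})-F(\Omega_{s=0})$ is half the second derivative at some $s\in(0,1)$. From now on $h=(1+sv)^{-1/n}$, $w$ and $K$ refer to this $s$. Then $h\to1$ in $C^{1,\gamma}(\Sp)$, and $\varphi=w/\delta$ satisfies $\varphi=(1-h_j)/\delta+o(1)$ in $L^2$. The normalization of $\Omega_j$ means that $\int_\Sp(h_j^{-n}-1)=0$ and $\int_\Sp\theta h_j^{-n-1}=0$. Hence
\begin{equation}\label{eq:orth}
\|\varphi\|\to1,\qquad\|\varphi_0\|+\|\varphi_1\|\to0 .
\end{equation}
On the boundary $x=R_j\theta/h(\theta)$, $\nu/(x\cdot\nu)=\nabla h/R_j$ and $d\omega=R_j^nh^{-n}d\theta$. Lemma~\ref{lem:variation} now gives
\begin{equation}\label{eq:IJ}
2d_j=I-J+o(1),\qquad I=\frac12\iint(\varphi(\theta)-\varphi(\theta'))^2k\,d\theta\,d\theta',\qquad J=\int\varphi^2W\,d\theta,
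\end{equation}
where
\[
k=\frac{R_j^{n+1}K(\theta,\theta')}{h(\theta)^nh(\theta')^n},\qquad W(\theta)=\frac1{h(\theta)}\int D\,k\,d\theta',\qquad D(\theta,\theta')=h(\theta)-\theta\cdot\nabla h(\theta').
\]
By homogeneity, $D$ is the remainder in the first-order Taylor expansion of $h$ at $\theta'$. Thus $0\leq D\leq C|\theta-\theta'|^{1+\gamma}$, and $D\to1-P_1$ uniformly. By Lemma~\ref{lem:decay},
\begin{equation}\label{eq:dyadic}
\int_{\tau/2<|\theta-\theta'|\leq\tau}|k|\,d\theta'\leq C\tau^{-2}\min\bigl(R_j\tau,(R_j\tau)^{-\alpha}\bigr),\qquad0<\tau\leq2 .
\end{equation}

\emph{Step 2: proof of }(b).
By Lemma~\ref{lem:limit} and the bound $D|k|\leq C|\theta-\theta'|^{1+\gamma-n}$, the function $W$ converges uniformly to $R^{n+1}\int(1-P_1)K_R\,d\theta'$. So does $J$.

Since $k$ is bounded from below, the region $|\theta-\theta'|\leq r$ contributes at least $-Cr^{n-1}$ to $I$. On the complement $k$ converges uniformly, and the integral of $P_\ell K_R$ over it tends to zero as $\ell\to\infty$. By \eqref{eq:FH},
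\[
\liminf I\geq R^{n+1}\sum_{2\leq\ell\leq\infty}a_\ell\int_{|\theta-\theta'|>r}(1-P_\ell)K_R\,d\theta'-Cr^{n-1}.
\]
As $K_R$ is bounded from below and $0\leq1-P_\ell\leq2$, we may let $r\to0$. This proves (b).

\emph{Step 3: the term $I$ when $R=\infty$.}
Let $E=\sum_\ell(1+\min(\kappa_\ell,R_j^2))\|\varphi_\ell\|^2$. Write $\varphi=\varphi^\flat+\varphi^\sharp$, where $\varphi^\flat$ contains the degrees with $\kappa_\ell\leq R_j^2$. Then $\|\varphi^\flat\|_{H^1}^2+R_j^2\|\varphi^\sharp\|^2\leq E$. With $M$ the maximal operator, we have the standard bound
\[
|\varphi^\flat(\theta)-\varphi^\flat(\theta')|\leq C|\theta-\theta'|\bigl(M|\nabla\varphi^\flat|(\theta)+M|\nabla\varphi^\flat|(\theta')\bigr).
\]
It follows that every symmetric kernel $k'\geq0$ satisfies
\begin{equation}\label{eq:Schur}
\iint(\varphi(\theta)-\varphi(\theta'))^2k'\,d\theta\,d\theta'\leq CE\,\sup_\theta\int\bigl(|\theta-\theta'|^2+R_j^{-2}\bigr)k'\,d\theta' .
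\end{equation}

Fix a small $r$ and a large $T$. Let $k^\circ=R_j^{n+1}K_\infty(R_j|\theta-\theta'|)$ for $r<R_j|\theta-\theta'|<T$, and $k^\circ=0$ otherwise. We apply \eqref{eq:Schur} in three regions. Where $R_j|\theta-\theta'|\geq T$ we take $k'=|k|$ and use \eqref{eq:dyadic}. Where $R_j|\theta-\theta'|\leq r$ we take the negative part of $k$, which is $O(R_j^{n+1})$ by Lemma~\ref{lem:limit}. In between we take $k'=|k-k^\circ|$, which is $o(R_j^{n+1})$ by the same lemma. With \eqref{eq:FH} this gives
\[
I\geq\sum_\ell\beta_\ell\|\varphi_\ell\|^2-\bigl(C(r+T^{-\alpha})+o(1)\bigr)E,\qquad\beta_\ell=\int(1-P_\ell)k^\circ\,d\theta' .
\]

Suppose that $\ell=\ell_j\geq1$ and $\ell/R_j\to\rho\in[0,\infty]$. Then
\[
\frac{\beta_\ell}{\min(\kappa_\ell,R_j^2)}\to\frac{m_{r,T}(\rho)}{\min(\rho^2,1)},
\]
where the right-hand side is extended to the endpoints by continuity. For $0<\rho<\infty$ this is the Mehler--Heine formula. For $\rho=0$ it follows from $1-P_\ell(\cos\vartheta)\sim\kappa_\ell\vartheta^2/(2(n-1))$ as $\ell\vartheta\to0$. For $\rho=\infty$ it follows from the decay of $P_\ell$, or from the Riemann--Lebesgue lemma if $n=2$.

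By Lemma~\ref{lem:half}, $\beta_\ell\geq\frac{c_0}2\min(\kappa_\ell,R_j^2)$ for all $\ell$ once $j$ is large. For fixed $\ell$, the limit of $\beta_\ell$ is $\kappa_\ell(\beta+O(r+T^{-\alpha}))/(n-1)$. Since $r$ and $T$ were arbitrary, we conclude that for each fixed $L$,
\begin{equation}\label{eq:I}
I\geq\frac\beta{n-1}\sum_{\ell\leq L}\kappa_\ell\|\varphi_\ell\|^2+\frac{c_0}2\sum_{\ell>L}\min(\kappa_\ell,R_j^2)\|\varphi_\ell\|^2-o(E).
\end{equation}

\emph{Step 4: the term $J$ when $R=\infty$.}
We claim that
\begin{equation}\label{eq:J}
J=\beta\|\varphi\|^2+o(E).
\end{equation}
A convex function $u$ satisfies $\sup_{B_\tau}|\nabla u|\leq C\tau^{-n-1}\int_{B_{2\tau}}|u|$ on concentric balls. We apply this to $h$ minus an affine function, and use Poincar\'e's inequality together with $|\nabla^2h|\leq\Delta h$. Let $M_\tau=e^{\tau^2\Delta_\Sp}$, whose kernel is at least $c\tau^{1-n}$ at distances up to $4\tau$. We obtain
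\begin{equation}\label{eq:D}
D(\theta,\theta')\leq C\tau^2\bigl(1+M_\tau(\Delta h)(\theta)\bigr)\qquad\text{for }|\theta-\theta'|\leq\tau .
\end{equation}
(For $\tau\geq1/4$ this is trivial.) On the sphere $\Delta h=(\Delta_\Sp+n-1)h\geq0$, and $\|\nabla_\Sp M_\tau h\|_\infty\leq\|\nabla_\Sp h\|_\infty\to0$. Integrating by parts, and summing over dyadic $\tau$ with \eqref{eq:dyadic}, we get
\begin{equation}\label{eq:W}
\int\chi^2|W|\,d\theta\leq C\|\chi\|^2+o(1)\|\chi\|_{H^1}^2,\qquad\chi\in H^1(\Sp).
\end{equation}
The bound $D\leq C\tau^{1+\gamma}$ and \eqref{eq:dyadic} also give $|W|\leq CR_j$.

Next we show that $\int\chi W\to\beta\int\chi$ for every smooth $\chi$. By \eqref{eq:dyadic}, \eqref{eq:D} and Lemma~\ref{lem:limit}, replacing $k/h(\theta)$ by $k^\circ$ changes $W$ by at most $C(r+T^{-\alpha})+o(1)$ in $L^1$. Since $D=\theta\cdot(\nabla h(\theta)-\nabla h(\theta'))$,
\[
\iint\chi(\theta)Dk^\circ\,d\theta'd\theta=\int\nabla h(\theta)\cdot\Bigl(\int\bigl(\chi(\theta)\theta-\chi(\theta')\theta'\bigr)k^\circ\,d\theta'\Bigr)d\theta .
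\]
The kernel $k^\circ$ is zonal with bounded second moment, so the inner integral is bounded. We may therefore replace $\nabla h$ by its uniform limit $\theta$, that is, replace $D$ by $\frac12|\theta-\theta'|^2$. Letting $j\to\infty$, and then $r\to0$ and $T\to\infty$, gives the limit $\beta\int\chi$.

Let $\chi=\sum_{\ell\leq L}\varphi_\ell$, which stays in a bounded subset of a finite-dimensional space. Then $\int\chi^2W=\beta\|\chi\|^2+o(1)$. By \eqref{eq:W} and the bound $|W|\leq CR_j$,
\[
\int\chi^2|W|\leq CE,\qquad\int(\varphi^\flat-\chi)^2|W|\leq\Bigl(\frac C{L^2}+o(1)\Bigr)E,\qquad\int(\varphi^\sharp)^2|W|\leq\frac{CE}{R_j}.
\]
By the Cauchy--Schwarz inequality, $|J-\beta\|\varphi\|^2|\leq(C/L+o(1))E$. As $L$ is arbitrary, \eqref{eq:J} follows.

To finish, fix $L\geq2$ with $c_0\kappa_L\geq4\beta$, and note that $\kappa_\ell>2(n-1)$ for $\ell\geq2$. Then \eqref{eq:orth}, \eqref{eq:I} and \eqref{eq:J} give $I-J\geq(c-o(1))E$ with $c>0$. Since $E\geq\|\varphi\|^2\to1$, part (a) follows from \eqref{eq:IJ}.
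\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
By scaling, and since $\mathcal A\leq C\delta$, it suffices to find $c,R_0>0$ such that
\begin{equation}\label{eq:main}
F(RB)-F(R\Omega)\geq c\,\delta(\Omega)^2R^{n-1}
\end{equation}
for all $R\geq R_0$ and all normalized convex $\Omega$. If there are none, we can find $R_j\to\infty$ and $\Omega_j\neq B$ with $\limsup d_j\leq0$.

By Theorem~\ref{thm:FL} for the ball, $F(R_j\Omega_j)\geq\LT{\sigma}{n}|B|R_j^n-CR_j^{n-1}$. Theorem~\ref{thm:Larson} then shows that $|\partial\Omega_j|$ is bounded. The inradius of $\Omega_j$ is at least $|\Omega_j|/|\partial\Omega_j|$, so it is bounded from below. Theorem~\ref{thm:FL} now gives
\[
|\partial\Omega_j|-|\partial B|\leq o(\delta_j^2)+CR_j^{-1/11}.
\]
By Blaschke's selection theorem and the isoperimetric inequality, $\delta_j\to0$. Then \eqref{eq:Fuglede} yields $\delta_j^2\leq CR_j^{-1/11}$. Thus Proposition~\ref{prop:local}(a) applies, and we have a contradiction.
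\end{proof}

The proof of sharpness splits a multiple eigenvalue, as Wolf and Keller \cite{WK} and Berger \cite{Berger} did for individual eigenvalues of the disc.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $Y$ be a real spherical harmonic of positive degree which occurs in the eigenspace of $\Lambda$. Let $v$ be $Y^2$ minus its mean, and define $\Omega_s$ as in Lemma~\ref{lem:variation} with $R=1$. For small $s$ this domain is convex, and it has volume $|B|$.

The slopes at $s=0$ of the branches issuing from an eigenvalue of $B$ are the eigenvalues of the matrix $-\frac1n\int_\Sp v\psi_k\psi_l$ on its eigenspace. This matrix has trace zero, because $\sum\psi_k^2$ is constant. Hence the contribution of the eigenvalues below $\Lambda$ changes by $O(s^2)$. At $\Lambda$ itself the matrix has a negative eigenvalue, since $\int vY^2=\int v^2>0$. The corresponding branch contributes at least $cs^\sigma$ for small $s>0$, and this dominates because $\sigma<2$.
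\end{proof}

\section{Optimality of the ball for all $\Lambda$}\label{sec:all}

We now apply the previous sections with $\sigma=3$. For a normalized convex domain $\Omega\neq B$ put
\[
\mathcal D_\Omega(\mu)=\delta(\Omega)^{-2}\bigl(\Tr(-\Delta_B-\mu)_-^3-\Tr(-\Delta_\Omega-\mu)_-^3\bigr).
\]
By the Krahn--Szeg\H o inequality, $\lambda_2(\Omega)\geq\lambda_*=2^{2/n}\lambda_1(B)$. Fix numbers $\lambda_1(B)<\mu_1<\mu_2<\lambda_*$.

\begin{lemma}\label{lem:D}
There are $c,C,\mu_0>0$, independent of $\Omega$, such that $\mathcal D_\Omega\geq0$ on $[0,\lambda_*]$, $\mathcal D_\Omega\geq-C$ everywhere, and $\mathcal D_\Omega\geq c$ on $[\mu_1,\lambda_*]\cup[\mu_0,\infty)$.
\end{lemma}

\begin{proof}
The bound on $[\mu_0,\infty)$ follows from \eqref{eq:main}. On $[0,\lambda_*]$ only the first eigenvalues enter, so by the Faber--Krahn inequality $\mathcal D_\Omega$ is non-negative and non-decreasing there. If $\mathcal D_{\Omega_j}$ tended to $-\infty$ at points of $[\lambda_*,\mu_0]$, then $\delta_j\to0$ by \eqref{eq:Berezin}. A subsequence would contradict Proposition~\ref{prop:local}(b).

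It remains to exclude that $\mathcal D_{\Omega_j}(\mu_1)\to0$. In that case $\lambda_1(\Omega_j)\to\lambda_1(B)$, so the inradii are bounded from below. Compactness and the equality case of the Faber--Krahn inequality give $\delta_j\to0$.

Let $R=\sqrt{\mu_1}$. The ball $RB$ has a single eigenvalue $\lambda$ below $1$. By \eqref{eq:T}, $K_R$ is a constant plus a positive multiple of the kernel of $A^\lambda$. On harmonics of degree $\ell\geq1$ the operator $-A^\lambda$ is the Dirichlet-to-Neumann map of $-\Delta-\lambda$. Its eigenvalue $N_\ell$ is strictly increasing and unbounded in $\ell$, by the variational principle. Hence
\[
\int(P_1-P_\ell)K_R\,d\theta'=c'(N_\ell-N_1)>0,\qquad2\leq\ell<\infty .
\]
These numbers are unbounded, so $K_R$ is not integrable, and the integral for $\ell=\infty$ is $+\infty$. Along a subsequence, Proposition~\ref{prop:local}(b) gives $\liminf\mathcal D_{\Omega_j}(\mu_1)>0$, a contradiction.
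\end{proof}

The next lemma is a stable form of Luttinger's inequality.

\begin{lemma}\label{lem:heat}
Let $t>0$. Every sequence of normalized convex domains $\Omega_j\neq B$ has a subsequence along which
\[
\int_0^\infty e^{-t\mu}\liminf_{j\to\infty}\mathcal D_{\Omega_j}(\mu)\,d\mu>0 .
\]
\end{lemma}

\begin{proof}
Suppose first that $\delta_j\to0$, and pass to a subsequence for which the limits $a_\ell$ exist. Let $K^\mu=\mu^{3+n}K_{\sqrt\mu}$. This is the kernel \eqref{eq:K} of the unit ball for the function $f_\mu(\lambda)=(\mu-\lambda)_+^3$ and the contour $|z|=\mu$. By Proposition~\ref{prop:local}(b),
\begin{equation}\label{eq:liminf}
\liminf\mathcal D_{\Omega_j}(\mu)\geq\frac12\sum_{2\leq\ell\leq\infty}a_\ell\int(P_1-P_\ell)K^\mu\,d\theta' .
\end{equation}
For $\mu\leq\lambda_1(B)$ both sides vanish.

In the ball $RB$ the function $b_t$ is a non-negative combination of the $P_\ell$ with $\ell\leq R$. It is therefore non-negative for $|\theta-\theta'|\leq c/R$. With Lemma~\ref{lem:decay} this gives $-C\mu^{3+n}\leq K^\mu\leq C\mu^{3+n}|\theta-\theta'|^{-n}$. Writing $P_1-P_\ell=(1-P_\ell)-(1-P_1)$, we see that the Laplace transform of the right-hand side of \eqref{eq:liminf} may be taken under the sum and the integral.

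To compute it, cut the time integral in \eqref{eq:A} at some $a<t/2$ instead of $1$. Put $\Psi_k=\psi_k(\theta)\psi_k(\theta')$ and $G(\lambda)=f_\mu'(\lambda)e^{2a\lambda}$. Then \eqref{eq:split} becomes
\[
K^\mu=-2\int_0^aq_s\sum_kf_\mu'(\lambda_k)e^{s\lambda_k}\Psi_k\,ds+\sum_{k,l}e^{-a(\lambda_k+\lambda_l)}\,\frac{G(\lambda_k)-G(\lambda_l)}{\lambda_k-\lambda_l}\,\Psi_k\Psi_l,
\]
with the quotient read as $G'(\lambda_k)$ when $\lambda_k=\lambda_l$. Integration against $e^{-t\mu}d\mu$ converges absolutely and replaces $f_\mu(\lambda)$ by $6t^{-4}e^{-t\lambda}$. The double sum is then $O(t-2a)$. Letting $a\to t/2$ we obtain
\begin{equation}\label{eq:Laplace}
\int_0^\infty e^{-t\mu}K^\mu\,d\mu=12\,t^{-3}\int_0^{t/2}q_s\,q_{t-s}\,ds .
\end{equation}

If $x,y\in B$ lie on the same side of a hyperplane through the origin, and $\bar y$ is the reflection of $y$, then $p_s(x,y)\geq p_s(x,\bar y)$. Hence $q_s$ is a non-increasing function of the angle between $\theta$ and $\theta'$. It is non-negative, and it is not constant since $\int P_1q_s\,d\theta'>0$. The kernel \eqref{eq:Laplace} inherits these properties. It is thus a constant plus a non-trivial positive mixture of indicator functions of proper caps centred at $\theta$.

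For $1\leq\ell<\infty$, the integral of $P_\ell$ over the cap of angle $\vartheta\in(0,\pi)$ is $c_n(\sin\vartheta)^{n-1}\widetilde P_{\ell-1}(\cos\vartheta)$. Here $\widetilde P_{\ell-1}$ is the normalized zonal harmonic in dimension $n+2$. It equals $1$ for $\ell=1$, and is less than $1$ at $\cos\vartheta$ for $\ell\geq2$. So $P_1-P_\ell$ has positive integral over every proper cap for $2\leq\ell\leq\infty$, and zero integral over $\Sp$. This settles the case $\delta_j\to0$.

Let $Z(\Omega)=\sum_ke^{-t\lambda_k(\Omega)}$, so that
\begin{equation}\label{eq:Z}
\int_0^\infty e^{-t\mu}\mathcal D_\Omega(\mu)\,d\mu=\frac{6\,(Z(B)-Z(\Omega))}{t^4\,\delta(\Omega)^2}.
\end{equation}
By the case just treated, Lemma~\ref{lem:D} and Fatou's lemma, $Z(\Omega)<Z(B)$ whenever $\delta(\Omega)$ is positive and small. Any convex domain can be deformed towards a ball by a sequence of continuous Steiner symmetrizations. These preserve convexity and volume, and they do not decrease $Z$ \cite{BLL}. Such a path, started at a domain which is not a ball, passes through small positive values of $\delta$. Hence $Z(\Omega)<Z(B)$ for every normalized convex $\Omega\neq B$.

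If $\delta_j$ does not tend to zero, pass to a subsequence along which it has a positive limit. We may assume that either $\Omega_j$ converges to a normalized convex domain other than $B$, or the inradii tend to zero. In the first case the eigenvalues converge, and we conclude by \eqref{eq:Z}. In the second case $\Tr(-\Delta_{\Omega_j}-\mu)_-^3\to0$ for every $\mu$, and the claim is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
We may assume that $\Omega$ is normalized. For $\Lambda\leq\lambda_*$ the theorem is the Faber--Krahn inequality. If the theorem is false, there are thus $\sigma_j\to\infty$, $\Lambda_j>\lambda_*$ and $\Omega_j\neq B$ for which strict inequality fails. By the Aizenman--Lieb identity this means that
\begin{equation}\label{eq:contr}
\int_0^\infty\rho_j(\mu)\,\mathcal D_{\Omega_j}(\mu)\,d\mu\leq0,\qquad\rho_j(\mu)=(1-\mu/\Lambda_j)_+^{\sigma_j-4}.
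\end{equation}
We may assume that $\sigma_j/\Lambda_j\to t\in[0,\infty]$.

Suppose that $t<\infty$. Then $\rho_j\to e^{-t\mu}$ pointwise. By Lemma~\ref{lem:D} the negative parts of $\mathcal D_{\Omega_j}$ are uniformly bounded and supported in $[0,\mu_0]$. Fatou's lemma gives $\int e^{-t\mu}\liminf\mathcal D_{\Omega_j}\,d\mu\leq0$ along every subsequence. For $t>0$ this contradicts Lemma~\ref{lem:heat}. For $t=0$ the integral is $+\infty$, by Lemma~\ref{lem:D}.

Suppose that $t=\infty$. By Lemma~\ref{lem:D} the integral in \eqref{eq:contr} is at least $c(\mu_2-\mu_1)\rho_j(\mu_2)-C\mu_0\rho_j(\lambda_*)$. This is positive for large $j$, since
\[
\frac{\rho_j(\lambda_*)}{\rho_j(\mu_2)}\leq\exp\Bigl(-\frac{(\sigma_j-4)(\lambda_*-\mu_2)}{\Lambda_j}\Bigr)\to0 .
\]
This last contradiction completes the proof.
\end{proof}

\end{document}
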